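\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{theo}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Res}{\mathrm{Res}}
\renewcommand{\div}{\mathrm{div}}

\title{Rigid maximal volume forms on projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the volume forms on $\p^n$ that come from maximal log Calabi--Yau pairs. In the plane they form, up to scalars, a single orbit of the Cremona group, with a very large stabiliser. We prove that for each $n\ge 3$ the orbits vary in families of arbitrarily large dimension, and that these forms can be birationally rigid. Every finite group occurs as a stabiliser for some $n$.

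In particular, rational maximal log Calabi--Yau threefolds are birationally unbounded, and they need not have a toric model, contrary to a conjecture of T.~Ducat.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Maximal forms}
We work over $\C$. A \emph{volume form} on a variety $X$ of dimension $n$ is a non-zero rational $n$-form $\omega$. It has an order $\ord_F(\omega)$ along every prime divisor $F$ of every normal variety birational to $X$, and it is \emph{logarithmic} if this order is always at least $-1$. A \emph{model} of $\omega$ is a normal projective variety $Y$, birational to $X$, along no divisor of which $\omega$ vanishes.

A logarithmic form that has a model is a \emph{Calabi--Yau form}. The divisor $D=-\div(\omega)$ on a model $Y$ is then reduced, and $(Y,D)$ is a log canonical pair with $K_Y+D\sim 0$. Conversely, every such pair defines a Calabi--Yau form, up to a scalar. We say that a Calabi--Yau form is \emph{maximal} if $n$ of its polar components meet, on a smooth projective variety where $\div(\omega)$ has simple normal crossing support; the choice of this variety does not matter. Maximal forms correspond to the maximal log Calabi--Yau pairs of mirror symmetry, also known as pairs of index one and coregularity zero.

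Two forms are \emph{equivalent} if a birational map sends one onto a constant multiple of the other, and $\Bir(\omega)$ denotes the group of self-equivalences of $\omega$. The basic maximal form is
$$\omega_0=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n},$$
and a pair has a \emph{toric model} if its form is equivalent to $\omega_0$.

For $n=2$, every maximal form is equivalent to $\omega_0$ \cite[Proposition~1.3]{GHK}. The group preserving $\omega_0$ is very large: it surjects onto Thompson's group $T$ \cite{Usn}, and Blanc proved that it is generated by $\mathrm{SL}(2,\mathbb{Z})$, the torus and one map of order $5$ \cite{Bla}. Corti and Kaloghiros extended the factorisation behind this result to all dimensions \cite{CK}.

It is natural to ask what remains of this picture for $n\ge 3$: how many maximal forms are there on $\p^n$, and what are their stabilisers? Maximal forms exist on some irrational threefolds \cite{Kal}, and such threefolds can occur as poles of maximal forms on $\p^4$ \cite[Remark~1.5]{Duc}. On a rational threefold no obstruction of this kind is available, and Ducat conjectured that every maximal form is then equivalent to $\omega_0$ (\cite[Conjecture~1.4]{Duc}; see also \cite[Conjecture~6.2]{Mor}, and \cite{EFM} for a version in all dimensions). He proved it for the forms having $\p^3$ itself as a model. Moreover, a general rational smooth Fano threefold is a model of $\omega_0$ \cite{LMV}.

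\subsection{The results}
We show that both halves of the two-dimensional picture collapse in every higher dimension.

\begin{theo}\label{Thm:Moduli}
Let $n\ge 3$, let $G$ be a subgroup of the symmetric group $\Sym_{n-2}$, and let $d$ be an integer. There is an algebraic family $(\omega_s)_{s\in\mathcal{T}}$ of maximal forms on $\p^n$, with $\dim\mathcal{T}\ge d$, such that for each $s\in \mathcal{T}$:
\begin{enumerate}
\item $\omega_s$ is equivalent to only finitely many members of the family;
\item $\Bir(\omega_s)$ is isomorphic to $G$.
\end{enumerate}
\end{theo}

So the Cremona group of $\p^3$ has free orbits on maximal forms, and every finite group is the stabiliser of a maximal form on some $\p^n$. As $\Bir(\omega_0)$ is infinite, no $\omega_s$ is equivalent to $\omega_0$, and Ducat's conjecture is false. It cannot be repaired by allowing a bounded list of further normal forms (Corollary~\ref{Coro:Unbounded}), or by multiplying with a torus (Corollary~\ref{Coro:Stable}).

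The reason is a rigidity property. By a \emph{Mori model} of a Calabi--Yau form we mean a $\Q$-factorial terminal model $Y$, together with a structure $Y\to B$ of Mori fibre space. The Mori models of $\omega_0$ include $\p^n$ and a great many fibrations. Ours have essentially one.

\begin{theo}\label{Thm:Rigid}
The forms of Theorem~$\ref{Thm:Moduli}$ can be chosen with the following property. Each of them has a Mori model $Y\to B$ whose generic fibre is a del Pezzo surface of degree $5$, and for any other Mori model $Y'\to B'$, the map $Y\dasharrow Y'$ induces a birational map $B\dasharrow B'$ and an isomorphism between the generic fibres.
\end{theo}

The construction plays two arithmetic facts against each other. A quintic del Pezzo surface is rational over any field, by a theorem of Enriques and Swinnerton-Dyer \cite{SD}. On the other hand, an anticanonical curve on it may have no point of degree less than $5$, and then no birational map that makes the surface rational can respect the curve. We take for this curve the generic fibre of a Halphen pencil of index $5$ with a nodal multiple fibre, which makes the form maximal, and we twist the surface as much as we like while keeping the curve fixed.

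The principle that sufficiently twisted fibrations are rigid goes back to Sarkisov and Pukhlikov \cite{Sar,Puk}. The idea of excluding Sarkisov links by comparing the boundedness of Fano varieties with the complexity of covering curves is due to Blanc, Lamy and Zimmermann \cite{BLZ}; see also \cite{BY}. It is the reason why the amount of twisting that we need is not explicit. The description of del Pezzo fibrations by spectral covers is familiar from \cite{FMW}. The closest earlier rigidity results for pairs are those of Araujo, Corti and Massarenti \cite{ACM}. They concern Calabi--Yau hypersurfaces of $\p^n$ with at most canonical singularities, whose forms are as far as possible from being maximal.

\section{Some reminders on volume forms and Sarkisov links}

A form is logarithmic as soon as it has only simple poles on one smooth projective variety where its divisor has simple normal crossing support. We will also use the following.

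\begin{lemm}\label{Lemm:Cover}
Let $f\colon X'\dasharrow X$ be dominant and generically finite. A volume form $\omega$ on $X$ is logarithmic if and only if $f^*\omega$ is.
\end{lemm}
\begin{proof}
Divisorial valuations of $\C(X')$ restrict to multiples of divisorial valuations of $\C(X)$, and all of the latter are obtained. If $F'$ lies over $F$ with ramification index $e$, then $1+\ord_{F'}(f^*\omega)=e\,(1+\ord_F(\omega))$.
\end{proof}

Recall the shape of a \emph{Sarkisov link} from $Y\to B$ to $Y'\to B'$ (see \cite{HM,CK}). There is a normal variety $T$, to which both $B$ and $B'$ map with connected fibres, and a chain
$$Z_0\dasharrow Z_1\dasharrow\dots\dasharrow Z_l$$
of flips, flops and inverse flips over $T$. The $Z_i$ are $\Q$-factorial, terminal and projective over $T$, with $\rho(Z_i/T)=2$. At the left end, either $Z_0=Y$, or $T=B$ and there is a $K$-negative extremal divisorial contraction $Z_0\to Y$. The same holds at the right end for $Z_l$ and $Y'\to B'$.

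\begin{prop}[Corti--Kaloghiros \cite{CK}]\label{Prop:CK}
Any two Mori models of a Calabi--Yau form $\omega$ are joined by a sequence of Sarkisov links in which $Y$, $Y'$ and all the $Z_i$ are models of $\omega$.
\end{prop}

The next observation is standard.

\begin{lemm}\label{Lemm:Central}
For each link, there is a terminal variety $Z$, projective over $T$ and isomorphic in codimension one to the $Z_i$, such that $-K_Z$ is ample over $T$.
\end{lemm}
\begin{proof}
We identify the planes $N^1(Z_i/T)_{\mathbb{R}}$. The two extremal contractions at the ends of the link, each divisorial or of fibre type, define linear forms $\gamma,\gamma'$ on this plane, by intersection with a contracted curve. The nef cones of the $Z_i$ are adjacent chambers, whose union is bounded by a ray in $\ker\gamma$ and a ray in $\ker\gamma'$. The contracted curves cover at least a divisor, so $\gamma$ and $\gamma'$ are non-negative on movable classes. The union is therefore $\{\gamma\ge0,\gamma'\ge 0\}$, and it contains $-K$ in its interior.

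If $-K$ is inside a chamber, we take for $Z$ the corresponding $Z_i$. Otherwise it lies on the wall of a flop, and we take the target of the flopping contraction.
\end{proof}

Finally, we need two results of Birkar.

\begin{prop}[{\cite[Theorem~1.1]{Bir21}}]\label{Prop:BAB}
Terminal Fano varieties of a given dimension form a bounded family.
\end{prop}

\begin{prop}[{\cite[Theorem~1.8]{Bir12}}]\label{Prop:VeryExc}
Let $f\colon V\to B$ be a projective morphism of normal varieties with connected fibres, and let $(V,D)$ be a $\Q$-factorial dlt pair with $K_V+D\sim R\ge0$. Assume that $R$ does not dominate $B$, and that each prime divisor of $B$ is the image of a prime divisor of $V$ not contained in $R$. Then a $(K_V+D)$-minimal model program over $B$ terminates, and contracts $R$.
\end{prop}

\section{Quintic del Pezzo surfaces through a curve of genus one}

Over an algebraically closed field, a quintic del Pezzo surface $X$ is the blow-up of four points of $\p^2$, no three of which are collinear. With the usual basis $h,e_1,\dots,e_4$ of $\Pic(X)$, it has five \emph{conic classes}
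$$f_i=h-e_i\quad (1\le i\le 4),\qquad f_5=2h-e_1-\dots-e_4.$$
Each defines a pencil without base-point. They form a basis of $\Pic(X)\otimes\Q$, their sum is $-2K_X$, and any ordering of them arises from such a presentation of $X$. Their restrictions to an anticanonical curve determine the surface:

\begin{lemm}\label{Lemm:Torelli}
Let $E$ be a smooth curve of genus one over a field $K$ of characteristic zero, and let $H$ be a line bundle of degree $5$ on $E$. Let $C\subset \Pic^2_{E/K}$ be a reduced divisor of degree $5$ whose geometric points $c_1,\dots,c_5$ satisfy
$$c_1+\dots+c_5=2H\quad\text{in }\Pic(E_{\overline{K}}).$$
Then there is a quintic del Pezzo surface $X$ over $K$, containing $E$ as an anticanonical divisor, such that $-K_X|_E= H$ and the conic classes restrict to $c_1,\dots,c_5$. Between two such surfaces, there is a unique isomorphism which is the identity on $E$.
\end{lemm}
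\begin{proof}
Suppose first that $K$ is algebraically closed. We embed $E$ in $\p^2$ by the class $h=H-c_5$, and define points $p_i\in E$ by $p_i=h-c_i$ for $i\le 4$. They are distinct. No three are collinear, since for instance $p_1+p_2+p_3-h=c_4-c_5\neq0$. Their blow-up has the required properties, because $3h-\sum p_i=H$ and $2h-\sum p_i=c_5$.

Conversely, let $X$ be as in the statement, with $f_i|_E=c_i$. The class $-K_X-f_5$ gives a birational morphism to $\p^2$, which embeds $E$ by $|H-c_5|$ and contracts four lines to the points $p_i$. So $X$ is the surface just constructed. An automorphism of $X$ which is the identity on $E$ fixes each $f_i$, because the $c_i$ are distinct. It descends to an automorphism of $\p^2$ fixing a cubic pointwise, and is trivial.

In general, this uniqueness provides a Galois descent datum on the pair constructed over $\overline K$. It is effective because $-K_X$ is ample.
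\end{proof}

\section{A criterion for rigidity}

We say that a variety is \emph{covered by curves of genus at most $g$} if it is dominated by an algebraic family of irreducible curves of geometric genus at most $g$, whose general member is not contracted. This is a birational property.

\begin{prop}\label{Prop:Criterion}
For each $n\ge3$ there is an integer $g(n)$ with the following property. Let $\omega$ be a Calabi--Yau form of dimension $n$, and let $Y\to B$ be a Mori model of $\omega$. Suppose that the generic fibre $X$ is a quintic del Pezzo surface over $K=\C(B)$, on which the poles of $\omega$ form a smooth curve $E$, and that:
\begin{enumerate}
\item every closed point of $E$ has degree at least $5$ over $K$;
\item the five conic classes are conjugate over $K$, and the field of definition of one of them is the function field of a variety $C$ which is not covered by curves of genus at most $g(n)$.
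\end{enumerate}
Then for every Mori model $Y'\to B'$ of $\omega$, the map $Y\dasharrow Y'$ induces a birational map $B\dasharrow B'$ and an isomorphism between the generic fibres.
\end{prop}
\begin{proof}
We first choose $g(n)$. By Proposition~\ref{Prop:BAB}, there is an integer $a$ such that every terminal Fano variety of dimension at most $n$ is embedded by $|-aK|$, with one of finitely many Hilbert polynomials. The Hilbert schemes of curves with Hilbert polynomial $2ax+1$ on these varieties are fibres of a projective morphism between schemes of finite type. Their irreducible components therefore have bounded degree in a fixed projective space. We let $g(n)$ be a bound for the genus of the general curve sections of these components.

The hypotheses only depend on $K$, $X$ and $E$. By Proposition~\ref{Prop:CK}, we may thus assume that $Y$ and $Y'$ are joined by a single link, all of whose varieties are models of $\omega$. Let $T$ be its base, and let $Z\to T$ be given by Lemma~\ref{Lemm:Central}. We study two cases.

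\smallskip
$(a)$ \emph{The case $\dim T<\dim B$.} We show that it does not occur. Here $Z_0=Y$, so $Y$ and $Z$ are isomorphic outside closed subsets of codimension two. For a general point $\tau\in T$, the fibre $Z_\tau$ is a terminal Fano variety of dimension $\delta=n-\dim T\ge 3$.

Over a dense open subset $B^\circ\subset B$, the morphism $Y\to B$ is a smooth family of quintic del Pezzo surfaces. Let $M\to B^\circ$ parametrise the smooth conics in its fibres. It factors as $M\to C^\circ\to B^\circ$, where $C^\circ$ is the \'etale cover of conic classes, which is birational to $C$, and the fibres of $M\to C^\circ$ are open subsets of $\p^1$. The fibres $M_\tau$ and $C^\circ_\tau$ over $\tau$ are smooth, of dimensions $\delta-1$ and $\delta-2\ge1$.

A subset of codimension two in $Y$ meets a general fibre of $Y\to B$ in a finite set, and a general conic avoids this set. So a general point of any component of $M_\tau$ gives a smooth rational curve $\Gamma$ in the smooth locus of $Z_\tau$. Its normal bundle is an extension of trivial bundles on $\p^1$, hence is trivial, and $-K_{Z_\tau}\cdot\Gamma=2$. The Hilbert scheme of $Z_\tau$ is then smooth of dimension $\delta-1$ at $[\Gamma]$. Distinct points of $M_\tau$ give distinct curves, so each component of $M_\tau$ is birational to a component of this Hilbert scheme.

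A general curve section of such a component has genus at most $g(n)$, and is not contracted by the map to $C^\circ_\tau$. Thus a general point of $C^\circ_\tau$ lies on a curve of genus at most $g(n)$. As $\tau$ is general, and curves of bounded genus form countably many algebraic families, one of these families dominates $C$. This contradicts $(2)$.

\smallskip
$(b)$ \emph{The case $\dim T=\dim B$.} Now $\C(T)=K$. The generic fibres of $Z$ and of the $Z_i$ over $T$ are smooth projective surfaces which are isomorphic in codimension one. They are thus all isomorphic to one surface $\widehat X$, which is del Pezzo because $-K_Z$ is relatively ample.

The link gives a birational morphism $\widehat X\to X$. If it is not an isomorphism, it factors through the blow-up of a closed point $p\in X$. The form $\omega$ has no zero on $Z_0$, so it does not vanish along the exceptional curve, and this forces $p\in E$. By $(1)$ we get $K_{\widehat X}^2\le 5-\deg p\le0$, which is impossible. So $\widehat X=X$.

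By $(2)$, the surface $X$ has Picard rank one. The birational morphism $X\to Y'_K$ given by the other end of the link is then an isomorphism, and the base $B'_K$ of the fibration $Y'_K\to B'_K$ is a point. This is the assertion.
\end{proof}

\section{Halphen pencils and the proof of Theorem~\ref{Thm:Rigid}}\label{Sec:Construction}

We fix once and for all an irreducible nodal plane cubic, and nine distinct smooth points $p_i$ on it such that $\OO(3)(-\sum p_i)$ has order exactly $5$ in its Picard group. Let $S$ be the blow-up of these points and $N\subset S$ the strict transform of the cubic. Then $S$ is a Halphen surface of index $5$: the system $|5N|$ is a pencil without base-point, and defines a genus one fibration $S\to\p^1$ (see \cite[\S2]{CD}). We choose the coordinate $t$ on $\p^1$ so that $5N$ is the fibre at infinity. Let $\omega_S$ be a $2$-form with $\div(\omega_S)=-N$. It is maximal, as one sees by blowing up the node.

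We write $k=\C(t)$, and let $E$ be the generic fibre, a curve over $k$. Its $j$-invariant has a pole at infinity, so is not constant. An exceptional curve of $S\to\p^2$ gives a line bundle $H$ of degree $5$ on $E$.

Let $E'=\Pic^2_{E/k}$. Over $\overline{k}$, the effective divisors of degree $5$ on $E'$ whose points add up to $2H$ form a complete linear system, which is Galois invariant. Since $k$ has trivial Brauer group, it is the system of a line bundle $H'$ on $E'$. We put $W=H^0(E',H')$, and fix a basis $w_1,\dots,w_5$ of this $k$-vector space.

Let $r=n-3$, let $z_0,\dots,z_r$ be homogeneous coordinates on $\p^r$, and put
$$B=\p^1\times\p^r,\qquad K=\C(B),\qquad \nu=\bigwedge_{j=1}^r d\log\frac{z_j}{z_0},\qquad \eta=\omega_S\wedge\nu.$$
(For $n=3$, this means $B=\p^1$ and $\nu=1$.) The form $\eta$ on $S\times\p^r$ is maximal and has no zero.

\begin{lemm}\label{Lemm:Index}
Every closed point of $E_K$ has degree divisible by $5$.
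\end{lemm}
\begin{proof}
Its closure is a divisor on $S\times\p^r$. The degree is the intersection number of this divisor with $5N\times\{z\}$, for $z\in\p^r$.
\end{proof}

Let $\lambda\in W\otimes_kK$ be a section whose zero divisor on $E'_K$ is reduced and irreducible. Lemma~\ref{Lemm:Torelli} associates to it a quintic del Pezzo surface $X_\lambda$ over $K$, containing $E_K$. Its conic classes are conjugate, so it has Picard rank one. The residue map
$$H^0(X_\lambda,K_{X_\lambda}+E_K)\to H^0(E_K,K_{E_K})$$
is an isomorphism of one-dimensional $K$-vector spaces. Hence there is a unique $n$-form $\omega_\lambda$ of the field $K(X_\lambda)$ over $\C$ whose divisor on $X_\lambda$ is $-E_K$ and whose residue along $E_K$ is $\eta$.

The surface $X_\lambda$ is rational over $K$ \cite{SD}, so $K(X_\lambda)\simeq\C(\p^n)$, and we can regard $\omega_\lambda$ as a form on $\p^n$.

\begin{lemm}\label{Lemm:Log}
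The form $\omega_\lambda$ is logarithmic.
\end{lemm}
\begin{proof}
Choose a smooth projective curve $\Delta$, finite over $\p^1$, over which $E$ acquires a rational point and semistable reduction. Let $\Sigma\subset P$ be the minimal Weierstrass model, where $P\to\Delta$ is a $\p^2$-bundle. Each fibre $\Sigma_p\subset P_p$ is a smooth or nodal irreducible cubic.

The pull-back $\omega_\Sigma$ of $\omega_S$ to $\Sigma$ is logarithmic by Lemma~\ref{Lemm:Cover}. Let $\omega_P$ be the $3$-form on $P$ with residue $\omega_\Sigma$ along $\Sigma$ and with divisor of the shape
$$\div(\omega_P)=-\Sigma+\sum_p a_pP_p.$$
By adjunction, $a_p=\ord_{\Sigma_p}(\omega_\Sigma)\ge-1$. All the pairs $(P_p,\Sigma_p)$ are log canonical. By inversion of adjunction \cite{Kaw}, so is the pair formed by $P$ and the sum of $\Sigma$ with any finite set of fibres. Therefore $\omega_P$ is logarithmic, and so is $\omega_P\wedge\nu$ on $P\times\p^r$.

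Over a finite extension $K'$ of $\C(\Delta\times\p^r)$, the surface $X_\lambda$ becomes the blow-up of four points on a plane cubic isomorphic to $E$. Two line bundles of degree $3$ on $E$ differ by a translation. After enlarging $K'$, we can thus identify this plane with $P_{K'}$, by an isomorphism that restricts to a translation of $E$. Translations preserve regular $1$-forms, so the pull-backs of $\omega_\lambda$ and $\omega_P\wedge\nu$ have the same divisor on $P_{K'}$ and the same residue. They are equal, and we conclude by Lemma~\ref{Lemm:Cover}.
\end{proof}

\begin{prop}\label{Prop:Model}
The form $\omega_\lambda$ is a maximal Calabi--Yau form. It has a Mori model whose base is birational to $B$ and whose generic fibre is $X_\lambda$.
\end{prop}
\begin{proof}
Over a dense open subset $B^\circ\subset B$, the surface $X_\lambda$ extends to a smooth projective family, on which the divisor of $\omega_\lambda$ is minus the extension of $E_K$. By resolution of singularities, we complete it to a smooth projective variety $f\colon V\to B$ with two properties. First, if $\widetilde S\subset V$ is the closure of $E_K$, then $\widetilde S\cup f^{-1}(B\setminus B^\circ)$ is a simple normal crossing divisor. Secondly, $\widetilde S\dasharrow S\times\p^r$ is a morphism. By Lemma~\ref{Lemm:Log},
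$$\div(\omega_\lambda)=R-D,$$
where $D$ is reduced, and $R\ge0$ lies over $B\setminus B^\circ$ and has no common component with $D$.

Let $Q$ be a prime divisor of $B$. We claim that it is the image of a prime divisor of $V$ not contained in $R$. This is clear if $Q$ meets $B^\circ$. Otherwise, take a prime divisor of $S\times\p^r$ with image $Q$, and let $Q'$ be its strict transform on $\widetilde S$. Then $Q'$ lies in exactly one component $F$ of $f^{-1}(B\setminus B^\circ)$, and $f(F)=Q$. Adjunction gives $\ord_F(\omega_\lambda)=\ord_{Q'}(\eta)\le0$, which proves the claim.

As $K_V+D\sim R$, Proposition~\ref{Prop:VeryExc} gives a birational contraction $V\dasharrow V_1$ over $B$ which contracts $R$ and does not change the generic fibre. So $V_1$ is a model, and $\omega_\lambda$ is a Calabi--Yau form. Since $\eta$ is maximal, $n-1$ of its polar components meet on $\widetilde S$. They are cut out by other components of $D$, so $\omega_\lambda$ is maximal.

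The variety $V_1$ is $\Q$-factorial and klt. Let $V_2\to V_1$ be a $\Q$-factorial terminalisation \cite[Corollary~1.4.3]{BCHM}. It only extracts divisors of non-positive discrepancy, along which $\omega_\lambda$ has non-positive order. Hence $V_2$ is again a model, with the same generic fibre. A $K_{V_2}$-minimal model program over $B$ ends with a Mori fibre space \cite[Corollary~1.3.3]{BCHM}, which is still a model. As $X_\lambda$ has Picard rank one, the generic fibre is never modified, and the final base is birational to $B$.
\end{proof}

It remains to choose $\lambda$ sufficiently twisted. Let $G\subset\Sym_{r+1}=\Sym_{n-2}$ act on $\p^r$ by permuting the coordinates, and let $m$ be a positive multiple of $(r+1)!$. Let $W_m\subset W$ be the $\C$-vector space spanned by the $t^jw_i$ with $0\le j\le m$. We denote by $\Lambda_m$ the space of $G$-invariant polynomials
$$\lambda=\sum_{|\mu|=m}\lambda_\mu z^\mu,\qquad\lambda_\mu\in W_m,$$
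which we regard as elements of $W\otimes_kK$ after division by $z_0^m$.

Fix a smooth projective surface $S'\to\p^1$ with generic fibre $E'$, on which $(w_1:\dots:w_5)$ defines a morphism to $\p^4$. On $S'\times\p^r$, let $A$ be the pull-back of $\OO_{\p^4}(1)$, and let $L$ be the pull-back of the ample class $\OO(1,1)$ of $B$. Each non-zero $\lambda\in\Lambda_m$ defines a divisor $C_\lambda\in|A+mL|$.

\begin{lemm}\label{Lemm:Genus}
If $m$ is large and $\lambda\in\Lambda_m$ is general, then $C_\lambda$ is smooth and irreducible, and is not covered by curves of genus at most $g(n)$.
\end{lemm}
\begin{proof}
Among the $G$-invariant forms of degree $m$ are powers of all the elementary symmetric polynomials, so these forms have no common zero on $\p^r$. The system defined by $\Lambda_m$ thus has no base-point, and it gives a generically finite morphism. Since $\dim(S'\times\p^r)\ge2$, its general member is smooth and irreducible by Bertini's theorem.

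The class $K_{S'\times\p^r}+A$ restricts to $H'$ on the generic fibre over $B$. So there is an integer $m_0$ such that $K_{S'\times\p^r}+A+m_0L$ is linearly equivalent to an effective divisor $\Theta$. For $m$ large, $C_\lambda$ is not a component of $\Theta$, and
$$K_{C_\lambda}\sim\big(\Theta+(m-m_0)L\big)|_{C_\lambda}.$$
Let $\Gamma$ be a general member of a covering family of curves on $C_\lambda$, of geometric genus $g$. It is not contained in $\Theta$, and $L\cdot\Gamma\ge1$ because $C_\lambda\to B$ is generically finite. We may assume that the total space of the normalised family is generically finite over $C_\lambda$. The ramification formula then gives
$$2g-2\ge K_{C_\lambda}\cdot\Gamma\ge m-m_0,$$
so $g>g(n)$ when $m$ is large.
\end{proof}

For $\lambda$ as in Lemma~\ref{Lemm:Genus}, the zero divisor of $\lambda$ on $E'_K$ is the generic point of $C_\lambda$. So $\omega_\lambda$ is defined, and $\C(C_\lambda)$ is the field of definition of a conic class. Proposition~\ref{Prop:Model} and Lemma~\ref{Lemm:Index} provide the other hypotheses of Proposition~\ref{Prop:Criterion}. Hence $\omega_\lambda$ has the property stated in Theorem~\ref{Thm:Rigid}. The families of Theorem~\ref{Thm:Moduli} will consist of such forms.

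\section{Equivalences and the proof of Theorem~\ref{Thm:Moduli}}

We keep the notation of Section~\ref{Sec:Construction}, with $m$ large.

Let $\mathcal{A}$ be the group of automorphisms of the $\C$-scheme $E$ which preserve the class of $H$. It acts on $k$ and fixes the $j$-invariant, so it acts on $k$ through a finite group. A curve of genus one has finitely many automorphisms preserving a class of degree $5$. Thus $\mathcal A$ is finite.

Each $\alpha\in\mathcal A$ induces an automorphism of $E'$ preserving $H'$, and hence a semilinear bijection $\alpha^*\colon W\to W$, defined up to a factor in $k^*$.

\begin{lemm}\label{Lemm:General}
A general $\lambda\in\Lambda_m$ satisfies the conclusions of Lemma~$\ref{Lemm:Genus}$, together with the following:
\begin{enumerate}
\item for each $\mu$, the five coordinates of $\lambda_\mu$ are polynomials in $t$ of degree $m$ without common root;
\item if $\alpha\in\mathcal A$ and $\alpha^*\lambda_\mu\in k\lambda_{\mu'}$, then $\alpha=1$ and $\mu,\mu'$ are in the same $G$-orbit.
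\end{enumerate}
\end{lemm}
\begin{proof}
The coefficients $\lambda_\mu$ can be chosen freely in $W_m$, one for each orbit. The only point to check is that for $\alpha\neq1$ there is some $v\in W_m$ with $\alpha^*v\notin kv$.

Suppose that there is none. Taking $v=w_i$ and $v=w_i+w_j$, we see that $\alpha^*$ multiplies all the $w_i$ by the same element of $k$. Taking $v=w_1+tw_2$, we see that $\alpha$ fixes $t$. As $H'$ is very ample, $\alpha$ acts trivially on $E'=\Pic^2_{E/k}$, so it is the translation by a point of order dividing $2$. It preserves $H$, so this order also divides $5$, and $\alpha=1$.
\end{proof}

We call $\lambda$ \emph{good} if it has all the properties of Lemma~\ref{Lemm:General}.

\begin{prop}\label{Prop:Equiv}
Let $\lambda,\lambda'$ be good, and let $\varphi$ be an equivalence from $\omega_\lambda$ to $\omega_{\lambda'}$. Then $\varphi$ is an isomorphism of $\C$-schemes $X_\lambda\to X_{\lambda'}$. Its restriction to $E_K$ is given by an element $\alpha\in\mathcal A$ and a substitution $z_j\mapsto c_jz_{\sigma(j)}$, with $c_j\in k^*$ and $\sigma\in\Sym_{r+1}$. Moreover, there is some $h\in k^*$ such that
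\begin{equation}\label{Eq:Coeff}
c^\mu\,\alpha^*\lambda'_\mu=h\,\lambda_{\sigma(\mu)}\qquad\text{for all }\mu.
\end{equation}
\end{prop}
\begin{proof}
Through $\varphi$, a Mori model of $\omega_{\lambda'}$ is also one of $\omega_\lambda$. By Proposition~\ref{Prop:Criterion}, $\varphi$ is an isomorphism $X_\lambda\to X_{\lambda'}$ lying over a $\C$-automorphism $\beta$ of $K$. It preserves the polar curve $E_K$, so $\beta$ fixes the $j$-invariant. Hence $\beta$ preserves $k$, which is the algebraic closure of $\C(j)$ in $K$.

The scheme of isomorphisms between two curves of genus one over $k$ is empty or is geometrically a finite union of curves of genus one. Any rational map from $\p^r_k$ to it is constant. So the restriction of $\varphi$ to $E_K$ is given by $\beta$ and an automorphism $\alpha$ of $E$. It preserves $H=-K_{X_\lambda}|_{E_K}$, so $\alpha\in\mathcal A$. Since $\varphi$ sends conic classes to conic classes,
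\begin{equation}\label{Eq:Prop}
(\alpha,\beta)^*\lambda'\in K^*\lambda.
\end{equation}

Up to the action on the field $k$, we can view $\beta$ as a birational transformation of $\p^r_k$. Let us show that it is linear. This is clear for $r\le1$, so let $r\ge2$. The five coordinates of $\lambda$ span a linear system $\mathcal L$ of hypersurfaces of degree $m$ in $\p^r_k$. It has no fixed component, because $C_\lambda$ is irreducible. Its general member is smooth, because the generic fibre of $C_\lambda\to S'$ is smooth. The same holds for the system $\mathcal L'$ of $\lambda'$, and \eqref{Eq:Prop} shows that $\beta$ sends $\mathcal L$ onto $\mathcal L'$.

Take general members $\Gamma\in\mathcal L$ and $\Gamma'\in\mathcal L'$ that correspond to each other, and let $\widetilde\Gamma$ be their common strict transform on a resolution $U$ of $\beta$. The pairs $(\p^r,\Gamma)$ and $(\p^r,\Gamma')$ are canonical. So the mobile part of $|K_U+\widetilde\Gamma|$ is the pull-back of $|\OO(m-r-1)|$ by each of the two morphisms $U\to\p^r$. As $m>r+1$, this implies that $\beta$ is an isomorphism.

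We now take residues along $E_K$: the map $(\alpha,\beta)$ multiplies $\eta=\omega_S\wedge\nu$ by a constant. The form $\alpha^*\omega_S$ is a multiple of $\omega_S$ by an element of $k^*$. Hence $\beta$ multiplies $\nu$, seen as an $r$-form on $\p^r_k$, by an element of $k^*$. It thus permutes the coordinate hyperplanes, and has the stated shape. Comparing coefficients in \eqref{Eq:Prop} gives \eqref{Eq:Coeff}.
\end{proof}

\begin{proof}[Proof of Theorems~$\ref{Thm:Moduli}$ and~$\ref{Thm:Rigid}$]
Let $\lambda$ be good. We first compute $\Bir(\omega_\lambda)$. An element of $G$ acts on $K$ and preserves the zero divisor of $\lambda$, so it lifts to $X_\lambda$ by Lemma~\ref{Lemm:Torelli}. This lift multiplies $\eta$, and hence $\omega_\lambda$, by the sign of the permutation. We obtain an embedding $G\subset\Bir(\omega_\lambda)$.

Conversely, let $\varphi\in\Bir(\omega_\lambda)$, and apply Proposition~\ref{Prop:Equiv} with $\lambda'=\lambda$. By Lemma~\ref{Lemm:General}(2), $\alpha=1$ and $\sigma$ sends each monomial of degree $m$ into its own $G$-orbit. Applying this to a monomial with pairwise distinct exponents, we find $\sigma\in G$. After composing with an element of $G$, we may assume that $\sigma=1$. Then \eqref{Eq:Coeff} says that $c^\mu$ does not depend on $\mu$, so all the $c_j$ are equal. Thus $\varphi$ is a $K$-automorphism of $X_\lambda$ which is the identity on $E_K$, and it is trivial by Lemma~\ref{Lemm:Torelli}. Hence $\Bir(\omega_\lambda)=G$.

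We now construct the family. Fix a non-zero linear form $\ell\colon W_m\to\C$, and a general $\lambda^0\in\Lambda_m$. The equations $\ell(\lambda_\mu)=\ell(\lambda^0_\mu)$, for all $\mu$, define an affine subspace of $\Lambda_m$ of dimension at least $5m+4$. Let $\mathcal T$ be a dense open subset of it consisting of good elements.

If $\lambda'\in\mathcal T$, each $\lambda'_\mu$ is determined by the line $k\lambda'_\mu$: by Lemma~\ref{Lemm:General}(1) it is determined up to a constant, and $\ell$ fixes this constant. So \eqref{Eq:Coeff} shows that, for given $\lambda$, there is at most one $\lambda'\in\mathcal T$ for each of the finitely many pairs $(\alpha,\sigma)$. Therefore $\omega_\lambda$ is equivalent to finitely many members of the family.

Finally, we can perform the construction of $X_\lambda$ and $\omega_\lambda$ for the generic point of $\mathcal T$, over the field $\C(\mathcal T\times B)$. The surface obtained is rational over this field. After shrinking $\mathcal T$, the $\omega_\lambda$ thus form an algebraic family of forms on $\p^n$. They are maximal by Proposition~\ref{Prop:Model}, and rigid by the end of Section~\ref{Sec:Construction}. It remains to take $m$ with $5m+4\ge d$.
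\end{proof}

\section{Unboundedness and stable equivalence}

\begin{coro}\label{Coro:Unbounded}
Let $n\ge3$. No family of log Calabi--Yau pairs over a base of finite type contains a model of each maximal form on $\p^n$.
\end{coro}
\begin{proof}
Suppose that there is one, with base $U$, and take a family as in Theorem~\ref{Thm:Moduli} with $\dim\mathcal T>\dim U$. Both are defined over a countable field $k_0\subset\C$. Choose $s\in\mathcal T$ such that $k_0(s)$ has transcendence degree $\dim\mathcal T$ over $k_0$, and $u\in U$ giving a model of $\omega_s$. Then $s$ is not algebraic over $k_0(u)$, so it has infinitely many conjugates under the automorphisms of $\C$ fixing $k_0(u)$. The corresponding forms are all equivalent to the form of the pair $u$, a contradiction.
\end{proof}

Let us denote by $\tau_a$ the standard form on a torus of dimension $a$.

\begin{coro}\label{Coro:Stable}
Let $\omega$ be one of the forms of Theorem~$\ref{Thm:Moduli}$, and let $\omega'$ be any logarithmic form of dimension $n$. If $\omega\wedge\tau_a$ and $\omega'\wedge\tau_a$ are equivalent for some $a$, then $\omega$ and $\omega'$ are equivalent.
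\end{coro}
\begin{proof}
Choose a smooth projective variety $V$ on which $\div(\omega')$ has simple normal crossing support. A \emph{stratum} is a component of an intersection of polar divisors, $V$ itself being allowed. Let $\mathcal R$ be the set of forms equivalent to $\Res_Z(\omega')\wedge\tau_b$, for some stratum $Z$ and some $b\ge0$.

The set $\mathcal R$ is closed under taking the residue along any divisorial valuation which is a pole. Indeed, on a smooth variety where the divisor of a logarithmic form has simple normal crossing support, the centre of such a valuation is a stratum. The valuation is therefore reached by finitely many blow-ups of strata \cite[Lemma~2.45]{KM}. At each blow-up, the residue on a new stratum is equivalent to the product of the residue on an old one with some $\tau_b$. It suffices to apply this to $Z\times(\p^1)^b$.

The form $\omega$ is an iterated residue of $\omega\wedge\tau_a\in\mathcal R$, so it is equivalent to some $\Res_Z(\omega')\wedge\tau_b$. As $\Bir(\omega)$ is finite, it contains no torus, and $b=0$. Then $\dim Z=n$, which means that $Z=V$.
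\end{proof}

The last statement shows that the index of the Halphen pencil is the only source of rigidity in our construction. If the pencil has index one, no amount of twisting produces a new form.

\begin{prop}\label{Prop:IndexOne}
Let $F_1=0$ be an irreducible nodal cubic and $F_0=0$ a general cubic. In Section~$\ref{Sec:Construction}$, replace $S$ with the blow-up of the base-points of the pencil $F_0+tF_1$, and $H$ with any line bundle of degree $5$ on its generic fibre $E$. Then every $\omega_\lambda$ is equivalent to $\omega_0$.
\end{prop}
\begin{proof}
The curve $E$ now has infinitely many $k$-points, so one of them lies on no line of $X_\lambda$. We blow it up and contract the five conics through it. This gives a plane $\p^2_K$, on which the divisor of $\omega_\lambda$ is minus a cubic isomorphic to $E_K$. Let $h$ be the class of this embedding, and $h_0$ that of the original one. If $h\ne h_0$, a general divisor of $|2h-h_0|$ consists of three distinct non-collinear points. The quadratic map with these base-points preserves the property of having a cubic as polar divisor and no zero \cite[Proposition~3.3]{Bla}, and replaces $h$ with $h_0$.

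We may thus assume that $h=h_0$. In affine coordinates, $\omega_\lambda$ is then a constant multiple of
$$\frac{dx\wedge dy\wedge dt}{F_0+tF_1}\wedge\nu=\frac{dx\wedge dy}{F_1}\wedge\frac{dw}{w}\wedge\nu,\qquad w=t+\frac{F_0}{F_1}.$$
The first factor is a maximal form in dimension two, so is equivalent to $\tau_2$.
\end{proof}

\end{document}
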